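# Topological orbit equivalence beyond ℤᵈ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal action of a virtually polycyclic group, or of a countable abelian group, on the Cantor space has the same orbits as a minimal homeomorphism. The same holds for free minimal actions of locally nilpotent groups, of solvable groups of finite Prüfer rank, and of the lamplighter group. More generally, an essentially free minimal action of a countable amenable group is orbit equivalent to a ℤ-action if and only if its orbit relation embeds continuously in $E_0$. The main tool is an absorption theorem with no étaleness hypothesis.

## 1. Introduction

Two actions on Cantor spaces are *orbit equivalent* if some homeomorphism carries the orbits of one onto the orbits of the other. The central problem of the subject goes back to Giordano, Putnam and Skau:

> Is every (free) minimal action of a countable amenable group on the Cantor space orbit equivalent to a ℤ-action?

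Ibarlucía and Melleray [IM, §5] ask whether the closure of the full group is a complete invariant of orbit equivalence for minimal actions of amenable groups. They observe that this would follow from a positive answer to the problem above.

### Previous results

Giordano, Putnam and Skau classified minimal ℤ-actions and minimal AF relations, which include the free minimal actions of locally finite groups [GPS1, GPS2]. With Matui, they solved the problem for ℤ² [GMPS1] and then for finitely generated abelian groups [GMPS3]. To my knowledge this has remained the best result (compare [Me, §1]). For example, the problem was open for the Heisenberg group and for $\bigoplus_{\mathbb N}\mathbb Z$.

Two weaker conclusions were obtained recently for general amenable groups. Glasner and Liu [GL] proved dynamical comparison, and deduced that every minimal Cantor action has the same *invariant measures* as a minimal homeomorphism. Elliott and Niu [EN] obtained a uniform measure-theoretic form of orbit equivalence with a ℤ-action.

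### New results

**Theorem A.** *Let a countable group Γ act minimally on a Cantor space $X$. In each of the following cases, some minimal homeomorphism of $X$ has exactly the same orbits as Γ.*

1. *Γ is virtually polycyclic, or abelian. The action need not be free.*
2. *Γ is amenable, the action is free, and every finitely generated subgroup acts with finite dynamic asymptotic dimension.*

By [CJMST, Theorem 1.3], case 2 covers **all** free minimal actions of the lamplighter group $\mathbb Z_2\wr\mathbb Z$, and of any group whose finitely generated subgroups are virtually solvable of finite Prüfer rank. This includes the locally nilpotent groups and the Baumslag–Solitar groups $BS(1,n)$.

Theorem A rests on an exact criterion. Let $E_0$ be the relation of eventual equality on $2^{\mathbb N}$. An equivalence relation $R$ on $K$ *embeds in $E_0$* if there is a continuous injection $f:K\to2^{\mathbb N}$ with $xRy\iff f(x)E_0f(y)$.

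An action is *essentially free* if $\mathrm{Fix}(\gamma)$ is null for every invariant probability measure whenever $\gamma\ne1$. We call it *étale* if every $\mathrm{Fix}(\gamma)$ is clopen. Free actions are étale, and the orbit relations of étale actions are exactly the étale equivalence relations (see [ET, §2]).

**Theorem B.** *Let a countable group Γ act minimally on a Cantor space, with orbit relation $R$. Assume that either*

- *(a) Γ is amenable and the action is essentially free, or*
- *(b) the action is étale and preserves a probability measure.*

*Then the action is orbit equivalent to a ℤ-action if and only if $R$ embeds in $E_0$. In case (b), this holds if and only if $R$ is the union of an increasing sequence of closed equivalence relations.*

The main new ingredient is the following absorption theorem. Its terminology is recalled in §2.

**Theorem C.** *Let $F$ be a minimal AF relation on a Cantor space, and let $K$ be a closed $F$-thin set. Let $R$ be an equivalence relation with $R=F\vee(R|K)$. Then $R\cong F$ if and only if $R|K$ embeds in $E_0$.*

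The earlier absorption theorems [GPS2, GMPS2, Ma, Me] require $F|K$ to be étale and to be open in an AF structure on $R|K$. Meeting such conditions is the purpose of the geometric constructions in [GMPS1, GMPS3]. Theorem C makes them unnecessary.

**Corollary D.** *For two actions covered by Theorem A, the following are equivalent:*

1. *they are orbit equivalent;*
2. *some homeomorphism carries the invariant probability measures of one onto those of the other;*
3. *the closures of their full groups are isomorphic as abstract groups.*

This answers the question of [IM] for these actions. I do not settle the problem for all amenable groups, but the next result identifies exactly what remains in the essentially free case.

**Corollary E.** *The following are equivalent.*

1. *Every essentially free minimal Cantor action of a countable amenable group is orbit equivalent to a ℤ-action.*
2. *The orbit relation of every Cantor action of a countable amenable group embeds in $E_0$.*

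Statement 2 is a continuous strengthening of a positive answer to Weiss's question, which asks whether Borel actions of amenable groups are hyperfinite.

### Sources of the ideas

The "Hilbert hotel" scheme used for Theorem C comes from earlier absorption theorems; see [Pu, MR, Me]. The new point is Lemma 4.1, which splits an AF relation along an *arbitrary* closed thin set.

Section 6 proves a continuous form of the union theorem of [CJMST], using the orthogonal marker idea of Gao and Jackson [GJ]. It is included for completeness; the locally nilpotent case is [SS, Theorem 1.2]. Section 7 adapts to the continuous setting a Borel reduction of Schneider and Seward [SS, §8].

## 2. Preliminaries

Unless stated otherwise, spaces are compact, metrizable and zero-dimensional. We regard each as a subset of ℝ, so that nonempty finite subsets have least elements.

For a relation $R$, we write $R[A]$ for the set of points related to a point of $A$, and $R|A$ for the restriction to $A$. We write $R\vee Q$ for the equivalence relation generated by $R$ and $Q$, and Δ for equality. We write $R\cong R'$ if a homeomorphism carries $R$ onto $R'$. The *kernel* of a map $s$ is $\ker s=\{(x,y):s(x)=s(y)\}$.

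An equivalence relation on $X$ is *elementary* if it is the kernel of a local homeomorphism $X\to X$. Equivalently, it is given by a finite clopen partition into towers, with the levels of each tower identified by homeomorphisms. A relation $F$ is *AF* if it is an increasing union of elementary relations $F_n$. Having fixed these, an *$F$-map* is a homeomorphism between clopen sets whose graph lies in some $F_n$.

A continuous map with graph in an elementary relation is locally one of its tower maps. This gives two standard facts [GPS2, §3]:

- If $D\subseteq D'$ are elementary, then $D$ is clopen in $D'$, and towers for $D'$ are obtained by cutting and stacking towers for $D$.
- Finitely many $F$-maps generate an elementary relation. Hence countably many generate an AF relation.

Let $F$ be a minimal AF relation on a Cantor space; *minimal* means that all classes are dense. Let $M(F)$ be the set of probability measures invariant under all Borel partial injections with graph in $F$. It is compact and nonempty, and its elements are atomless with full support.

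A Borel set is *$F$-thin* if it is null for every $\mu\in M(F)$. By Dini's theorem, a closed thin set has clopen neighbourhoods of uniformly small measure. If $A,B$ are clopen and $\mu(A)<\mu(B)$ for all $\mu\in M(F)$, then some $F$-map sends $A$ into $B$ [MR, §3].

A set is *sparse* for an equivalence relation if it meets every class at most once. We use two theorems about AF relations.

**(F1)** [GPS1, GPS2]. The minimal AF relations on a Cantor space are exactly the orbit relations of minimal homeomorphisms. Two minimal homeomorphisms are orbit equivalent if and only if some homeomorphism carries the invariant probability measures of one onto those of the other.

**(F2)** [GPS2, Lemma 4.15], [MR, Theorem 3.11], [Me, §4]. Let $F$ be a minimal AF relation on a Cantor space $X$. Every homeomorphism between two closed $F$-sparse sets extends to a homeomorphism $g$ of $X$ with $(g\times g)(F)=F$.

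## 3. Relations that embed in $E_0$

A *filtration* of an equivalence relation $Q$ on $K$ is a sequence of equivalence relations $\Delta=Q_0\subseteq Q_1\subseteq\cdots$ with union $Q$, such that each $Q_{n+1}\setminus Q_n$ is compact in $K\times K$. Every AF relation has one.

**Lemma 3.1.** *$Q$ embeds in $E_0$ if and only if it has a filtration.*

*Proof.* Given an embedding, pull back the relations "equal from coordinate $n$ on".

Conversely, let $(Q_n)$ be a filtration. Each $K_n=K/Q_n$ is compact and metrizable; fix a metric on it. Consider the quotient map $p_n:K_n\to K_{n+1}$. The pairs of distinct points that it identifies form a compact set, namely the image of $Q_{n+1}\setminus Q_n$. Hence $p_n$ is locally injective. Inductively, $K_{n+1}$ is a finite union of closed zero-dimensional sets, so it is zero-dimensional.

Choose finite clopen partitions $\mathcal P_n$ of $K_n$ recursively, so that:

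- $p_n$ is injective on each atom of $\mathcal P_n$;
- for $k\le n$, two points of $K_k$ whose images lie in the same atoms of $\mathcal P_k,\dots,\mathcal P_n$ are at distance at most $2^{-n}$.

The second condition holds once $\mathcal P_n$ is fine enough. Indeed, $K_k\to K_n$ is injective on each of the finitely many compact cells determined by $\mathcal P_k,\dots,\mathcal P_{n-1}$.

Let $c_n(x)$ be the atom of $\mathcal P_n$ containing the image of $x$. Then $xQ_ky$ if and only if $c_n(x)=c_n(y)$ for all $n\ge k$. Encode the atoms of each $\mathcal P_n$ by binary words of a common positive length, and concatenate. ∎

Now let a countable group Γ act on $X$, with orbit relation $R$. A subset of $X$ is *constructible* if it is a finite Boolean combination of closed sets. Such a set is a finite disjoint union of locally closed sets, and hence a countable disjoint union of compact sets.

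Call a subset of $R$ *simple* if it is a finite union of sets $\{(x,\gamma x):x\in C\}$ with $\gamma\in\Gamma$ and $C$ constructible. Call a map simple if its graph is. Simple sets are closed under finite unions, intersections, differences, inverses and compositions. In particular, kernels of simple maps are simple. If $D$ is simple and reflexive, then the sets $D[x]$ have bounded size and the map $x\mapsto\min D[x]$ is simple.

**Lemma 3.2.** *If $R$ is an increasing union of simple equivalence relations $D_n$, then $R$ embeds in $E_0$.*

*Proof.* Assume $D_0=\Delta$, and put $m_n(x)=\min D_n[x]$. Define a partial map $f$ by
$$f(x)=m_{n+1}(x)\quad\text{if } m_n(x)=x\ne m_{n+1}(x).$$
For each $x$ there is at most one such $n$.

The edges $\{x,f(x)\}$ form a forest. Indeed, $f(x)<x$, so the largest vertex of a cycle would have two images under $f$. Each $m_n(x)$ either equals $m_{n+1}(x)$ or is sent to it by $f$. Hence the components of the forest are the orbits.

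Partition the domain of $f$ into countably many compact sets, on each of which $n$ is constant and $f$ agrees with one element of Γ. The corresponding restrictions $\theta_1,\theta_2,\dots$ of $f$ are homeomorphisms between compact sets.

Each path in the forest is labelled by a word in the $\theta_j^{\pm1}$, and the path has no backtracking exactly when the word is reduced. So $R$ is the *disjoint* union of the graphs of the reduced words. Each of these graphs is compact.

Let $Q_j$ be the equivalence relation generated by $\theta_1,\dots,\theta_j$. It lies in some $D_n$, so its classes have bounded size. It is therefore the union of finitely many of these disjoint graphs. Thus $(Q_j)$ is a filtration, and Lemma 3.1 applies. ∎

**Lemma 3.3.** *If the action is étale and $R$ is an increasing union of closed equivalence relations $Q_n$, then $R$ embeds in $E_0$.*

*Proof.* Exhaust Γ by increasing finite symmetric sets $S_n\ni1$. Put
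$$P_n=Q_n\cap\{(x,sx):x\in X,\ s\in S_n\}.$$
We show that, for each $n$, injective $P_n$-paths have bounded length. Then $P_n$ generates a simple equivalence relation, and Lemma 3.2 applies.

Encode a path by its starting point and a sequence of elements of $S_n$. Injectivity is a closed condition, since fixed-point sets are clopen. If the lengths were unbounded, compactness would give an infinite injective path. It lies in one $Q_n$-class $C$, which is compact and countable.

The infinite injective $P_n$-paths in $C$ form a nonempty compact subset of $C\times S_n^{\mathbb N}$. Deleting the first step maps this set continuously into itself. Take a minimal nonempty closed invariant subset. By Baire's theorem, the starting point is constant on a nonempty relatively open part of it. By minimality, some path returns to this part under the shift, and so visits a point twice. This is a contradiction. ∎

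## 4. The absorption theorem

In this section $X$ is a Cantor space.

**Lemma 4.1 (splitting).** *Let $F$ be a minimal AF relation and $K$ a closed $F$-thin set. There is a minimal AF relation $G\subseteq F$ such that $K$ is $G$-sparse and $F=G\vee(F|K)$.*

*Proof.* Let $D\subseteq F_m$ be elementary. A *splice* of $D$ is an $F$-map $\theta:A\to B$ such that $A\cap B=\emptyset$ and $A\cup B$ is $D$-sparse. Each class of $D\vee\theta$ is then either a $D$-class, or a union $D[x]\cup D[\theta x]$ for a unique $x\in A$. By stacking towers one at a time, we can pass from $D$ to $F_m$ by finitely many splices.

*Step 1.* We construct elementary relations $D_0=\Delta$ and $D_{n+1}=D_n\vee\theta_n$ with union $F$, where $\theta_n:A_n\to B_n$ is a splice of $D_n$, such that:

(∗) For every $x\in K$ and every nonempty clopen $O$, there is $n$ with $x\in A_n$, $\theta_nx\in O$ and $D_n[\theta_nx]\cap K=\emptyset$.

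Enumerate the nonempty clopen sets. Suppose we have reached the relation $D$ and must treat the $i$-th set $O$. The set $D[K]$ is closed and thin, so there is a nonempty $D$-sparse clopen set $O'\subseteq O\setminus D[K]$. Choose a clopen $N\supseteq K$, disjoint from $D[O']$, with $\mu(N)<\mu(O')$ for all $\mu\in M(F)$. Let τ be an $F$-map from $N$ into $O'$.

Partition $N$ into $D$-sparse clopen sets $N_1,\dots,N_r$. The classes $D[\tau x]$, for $x\in N$, are pairwise distinct and miss $N$. Hence $\tau|N_1,\dots,\tau|N_r$ are successive splices. When $x$ is treated, the class of $\tau x$ is still $D[\tau x]$, which misses $K$. This gives (∗) for $O$. Continue splicing until some $F_m$ with $m\ge i$ is reached, then pass to the next clopen set.

*Step 2.* We discard every edge that joins two classes both meeting $K$. Put
$$A_n'=\{x\in A_n: D_n[x]\cap K=\emptyset\ \text{ or }\ D_n[\theta_nx]\cap K=\emptyset\}.$$
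This set is open, because $D_n[K]$ is closed. Let $G^{(n)}\subseteq D_n$ be generated by the maps $\theta_j|A_j'$ with $j<n$, and let $G=\bigcup_nG^{(n)}$. Then $G$ is generated by countably many $F$-maps, so it is AF.

We claim that for every $n$:

- a $D_n$-class missing $K$ is a single $G^{(n)}$-class;
- in a $D_n$-class meeting $K$, every $G^{(n)}$-class contains exactly one point of $K$.

This is clear for $n=0$. Suppose $\theta_n$ joins two $D_n$-classes. If neither meets $K$, the edge is kept and they become one class. If exactly one meets $K$, the other is attached to one of its $G^{(n)}$-classes. If both meet $K$, the edge is discarded. In each case the claim persists.

It follows that an $F$-class missing $K$ is a $G$-class, and that every other $G$-class contains exactly one point of $K$. So $K$ is $G$-sparse and $F=G\vee(F|K)$. Classes of the first kind are dense because $F$ is minimal. Classes of the second kind are dense by (∗). ∎

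The next lemma is the usual Glimm–Effros construction, with control on measures.

**Lemma 4.2.** *Let $G=\bigcup_mG_m$ be a minimal AF relation. There is a continuous injection $f:2^{\mathbb N}\to X$ with $G$-thin image such that $\alpha E_0\beta\iff f(\alpha)\,G\,f(\beta)$.*

*Proof.* We choose nonempty clopen sets $X=V_0\supseteq V_1\supseteq\cdots$, integers $m_0<m_1<\cdots$, and $G$-maps $\sigma_n$ from $V_{n+1}$ into $V_n$. For $s\in2^n$, let $g_s=\sigma_0^{s_0}\cdots\sigma_{n-1}^{s_{n-1}}$, defined on $V_n$.

Given $V_n$, choose $m_n$ so that $G_{m_n}$ contains the graphs of all $g_s$ with $s\in2^n$. By minimality there are $a,b\in V_n$ with $(a,b)\in G\setminus G_{m_n}$. Let $\sigma_n$ be a $G$-map sending $a$ to $b$. Shrink its domain $V_{n+1}\ni a$ so that:

- $V_{n+1}$ and $\sigma_nV_{n+1}$ lie in $V_n$ and have disjoint $G_{m_n}$-saturations;
- $\mu(V_{n+1})<4^{-n}$ for all $\mu\in M(G)$;
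- $\operatorname{diam}(g_sV_{n+1})<2^{-n}$ for all $s\in2^{n+1}$.

Let $f(\alpha)$ be the unique point of $\bigcap_ng_{\alpha|n}V_n$. Then $f$ is continuous and injective. Its image has measure at most $2^{n+1}4^{-n}$ for every $n$, so it is thin.

If α and β agree from coordinate $n$ on, then $f(\beta)=g_{\beta|n}g_{\alpha|n}^{-1}f(\alpha)$. If $\alpha_n\ne\beta_n$, then $f(\alpha)$ and $f(\beta)$ are not $G_{m_n}$-equivalent, by the first condition. These two facts give the required equivalence. ∎

**Lemma 4.3.** *Let $G$ be a minimal AF relation and $K$ a closed $G$-sparse set. If $Q$ is an equivalence relation on $K$ that embeds in $E_0$, then $G\vee Q\cong G$.*

*Proof.* Let $L=(K\times\{0,1,2,\dots\})\cup\{\infty\}$ be the one-point compactification. Let $P$ be the equivalence relation on $L$ that is a copy of $Q$ on each $K\times\{n\}$ with $n\ge1$, and is equality elsewhere.

Let $(Q_m)$ be a filtration of $Q$. Putting $Q_m$ on the copies $1,\dots,m$ and equality elsewhere gives a filtration of $P$. By Lemmas 3.1 and 4.2, we may therefore regard $L$ as a closed $G$-thin subset of $X$ with $G|L=P$.

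The set $K\times\{0\}$ is then $G$-sparse. By (F2), after moving $L$ by a homeomorphism that preserves $G$, we may assume that $(x,0)=x$ for all $x\in K$.

By Lemma 4.1, there is a minimal AF relation $H$ such that $L$ is $H$-sparse and
$$G=H\vee P.$$
Let $P'$ be the relation on $L$ that is a copy of $Q$ on *every* $K\times\{n\}$, including $n=0$. Then
$$G\vee Q=H\vee P'.$$

The shift $(x,n)\mapsto(x,n+1)$, $\infty\mapsto\infty$ is a homeomorphism between the closed $H$-sparse sets $L$ and $L\setminus(K\times\{0\})$. It carries the off-diagonal pairs of $P'$ onto those of $P$. By (F2) it extends to a homeomorphism of $X$ preserving $H$. This homeomorphism carries $G\vee Q$ onto $G$. ∎

**Proof of Theorem C.** AF relations embed in $E_0$ by Lemma 3.1, so the condition is necessary. Conversely, suppose that $R|K$ embeds in $E_0$, and take $G$ from Lemma 4.1. Then $F=G\vee(F|K)$ and $R=G\vee(R|K)$. Two applications of Lemma 4.3 give $R\cong G\cong F$. ∎

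**Corollary 4.4.** *Let $F\subseteq R$ be equivalence relations, with $F$ minimal and AF. Suppose that $R[x]=F[x]$ for all $x$ outside a σ-compact $F$-thin set $Y$. If $R$ embeds in $E_0$, then $R\cong F$.*

*Proof.* Write $Y=\bigcup_nY_n$ with each $Y_n$ compact. Take clopen sets $U_n$ decreasing to a point $x_0$. By minimality and compactness there are integers $m_n$ with $F_{m_n}[U_n]=X$. The set
$$K=\{x_0\}\cup\bigcup_n\bigl(U_n\cap F_{m_n}[Y_n]\bigr)$$
is closed and thin, and $Y\subseteq F[K]$. If $(x,y)\in R\setminus F$, then both $x$ and $y$ lie in $Y$. Hence $R=F\vee(R|K)$, and Theorem C applies. ∎

## 5. Proof of Theorem B

Let Γ act on $X$. A map $X\to X$ is *local* if it agrees with an element of Γ on each piece of a finite clopen partition. For finite sets $S\subseteq\Gamma$ and $A\subseteq X$, put $\partial_SA=\{x\in A:Sx\not\subseteq A\}$.

The action *has Følner tilings* if, for every finite $S$ and every $\varepsilon>0$, there is a local map all of whose fibres $A$ satisfy $|\partial_SA|\le\varepsilon|A|$.

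**Proposition 5.1.** *Suppose a minimal Cantor action has Følner tilings, and that the topological boundary of each $\mathrm{Fix}(\gamma)$ is null for every invariant probability measure. Then its orbit relation $R$ contains a minimal AF relation $F$ such that:*

- *every $\mu\in M(F)$ is Γ-invariant;*
- *$R[x]=F[x]$ for all $x$ outside a σ-compact $F$-thin set.*

*Proof.* Exhaust Γ by increasing finite symmetric sets $S_n\ni1$. Starting from $s_0=\mathrm{id}$, we construct local maps $s_n=t_n\circ s_{n-1}$ whose fibres $A^*$ satisfy
$$|\partial_{S_n}A^*|\le2^{-n}|A^*|.\tag{1}$$

Given $s_{n-1}$, choose a finite symmetric $T\ni1$ with $s_{n-1}(x)\in Tx$ for all $x$. Let $t_n$ be a local map whose fibres $A$ satisfy $|\partial_{TS_n}A|\le\varepsilon|A|$. The fibres of $s_n$ are the sets $A^*=s_{n-1}^{-1}(A)$.

If $x\in A\setminus\partial_{TS_n}A$, then $S_nx\subseteq A^*$. Also $A^*\subseteq TA\subseteq A\cup T\,\partial_{TS_n}A$. Therefore
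$$|A^*\setminus\partial_{S_n}A^*|\ge(1-\varepsilon)|A|,\qquad|A^*|\le(1+|T|\varepsilon)|A|,$$
and (1) holds when ε is small.

The relations $F_n=\ker s_n$ are elementary and increasing. Let $F$ be their union. By (1), every $F_n$-class with $n\geq1$ contains a set $S_nx$. For a nonempty open set $O$ and large $n$, every set $S_nx$ meets $O$. So $F$ is minimal.

Put $B_\gamma=\{x:(x,\gamma x)\notin F\}$. By (1), $\mu(B_\gamma)\le2^{-n}$ whenever $\mu\in M(F)$ and $\gamma\in S_n$. Thus every $B_\gamma$ is $F$-thin, and so every $\mu\in M(F)$ is Γ-invariant. In particular, the union $Y_0$ of the boundaries of the fixed-point sets is $F$-thin.

Suppose $x\notin B_\gamma\cup Y_0$. For some $n$, the maps $s_n$ and $s_n\circ\gamma$ agree at $x$. Near $x$ they are given by two elements of Γ. Since $x\notin Y_0$, they agree on a neighbourhood of $x$. Hence $\overline{B_\gamma}\subseteq B_\gamma\cup Y_0$, and $\bigcup_\gamma\overline{B_\gamma}$ is the required σ-compact thin set. ∎

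We obtain Følner tilings from two recent theorems.

**(F3)** (Glasner–Liu [GL]). Let a countably infinite amenable group act on $X$. If $A,B$ are clopen and $\mu(A)<\mu(B)$ for all invariant probability measures, then some local map sends $A$ injectively into $B$. If the action is free, then $X$ has finite clopen partitions $\{gV_i:g\in\Phi_i\}_i$ in which the finite sets $\Phi_i\subseteq\Gamma$ are arbitrarily good Følner sets.

**(F4)** (Elek–Timár [ET, Theorem 1]). A minimal étale Cantor action has Følner tilings if it preserves a probability measure and its orbit relation is topologically amenable.

For the actions in Theorem A(2), the tilings are already provided by [CJMST, Theorem 1.4]. That part of Theorem A therefore does not depend on (F3) or (F4).

The following construction lets us transfer information from free actions to non-free ones.

**Lemma 5.2.** *Let a countable group $W$ act on $Z$, and let $Z_0$ be the set of points with trivial stabilizer. There are a free $W$-space Ω and a closed invariant set $\tilde Z\subseteq Z\times\Omega$ whose fibre $\tilde Z_x$ is a single point for every $x\in Z_0$.*

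*Proof.* For $w\ne1$, partition $Z\setminus\mathrm{Fix}(w)$ into countably many compact open sets $V$ with $wV\cap V=\emptyset$. Colour the points greedily, one set at a time. This gives a continuous map $c_w:Z\setminus\mathrm{Fix}(w)\to\{0,1,2\}$ with $c_w(wx)\ne c_w(x)$.

The map $\pi(x)=(c_w(vx))_{w\ne1,\,v\in W}$ is continuous on $Z_0$. It is equivariant for the action $(u\omega)(w,v)=\omega(w,vu)$. Let Ω be the closure of its image. Every $\omega\in\Omega$ satisfies $\omega(w,w)\ne\omega(w,1)$, so Ω is free. Take $\tilde Z$ to be the closure of the graph of π. ∎

**Lemma 5.3.** *An essentially free minimal Cantor action of an amenable group has Følner tilings.*

*Proof.* The group is infinite, by minimality. Apply Lemma 5.2 to $X$. The free part $X_0$ is dense, so all fibres $\tilde X_x$ are nonempty.

Fix a small $\delta>0$. By (F3), partition Ω into clopen sets $gV_i$, $g\in\Phi_i$, where the $\Phi_i$ are very good Følner sets of size greater than $1/\delta$. The sets $V_i'=\{x:\tilde X_x\subseteq V_i\}$ are open. Their translates $gV_i'$, $g\in\Phi_i$, are pairwise disjoint and cover $X_0$. By Dini's theorem there are clopen sets $V_i''\subseteq V_i'$ such that $C=X\setminus\bigcup_i\Phi_iV_i''$ has measure less than $\delta/2$ for every invariant probability measure.

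Choose $\Phi_i'\subseteq\Phi_i$ with $\delta\le|\Phi_i'|/|\Phi_i|\le2\delta$. By (F3), some local map $j$ sends $C$ injectively into $\bigcup_i\Phi_i'V_i''$. Define $t(gv)=v$ for $g\in\Phi_i$ and $v\in V_i''$, and put $t(x)=t(jx)$ for $x\in C$.

Each nonempty fibre of $t$ consists of an injective image $\Phi_iv$ of $\Phi_i$ and at most $2\delta|\Phi_i|$ further points. So the fibres can be made arbitrarily good Følner sets. ∎

**Proof of Theorem B.** If the action is orbit equivalent to a ℤ-action, then $R$ is AF by (F1), so it embeds in $E_0$.

Conversely, suppose that $R$ embeds in $E_0$. In case (a), the action has Følner tilings by Lemma 5.3. In case (b), $R$ is Borel hyperfinite, hence Borel amenable. By Renault's theorem [Re] that Borel and topological amenability coincide, (F4) gives Følner tilings. In both cases Proposition 5.1 and Corollary 4.4 show that $R$ is AF. Now apply (F1).

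Finally, a relation that embeds in $E_0$ is an increasing union of closed equivalence relations. In case (b) the converse is Lemma 3.3. ∎

## 6. Finite dynamic asymptotic dimension

Let Λ act freely on $X$. For a finite symmetric set $S\subseteq\Lambda$, the *$S$-components* of $U\subseteq X$ are the components of the graph on $U$ with edges $\{x,sx\}$, $s\in S$.

The action has *dynamic asymptotic dimension at most $d$* if, for every such $S$, there is a clopen cover $U_0,\dots,U_d$ of $X$ whose members have $S$-components of bounded size. For our spaces this agrees with the usual definition [CJMST, §10].

**Proposition 6.1.** *Let Γ act freely on $X$. Suppose that Γ is an increasing union of subgroups $\Gamma_k$, $k\ge1$, each acting with finite dynamic asymptotic dimension $d_k$. Then the orbit relation is an increasing union of closed simple equivalence relations.*

*Proof.* We construct local maps $\phi_n$ such that any two points of an orbit have the same image under $\phi_n$ for all large $n$. The relations $\bigcap_{n\ge m}\ker\phi_n$ are then as required.

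*The scales.* Put $b_k=d_{k+1}+2$. We choose finite symmetric sets $1\in S_k\subseteq\Gamma_k$ recursively, so that they exhaust Γ.

Given $S_k$, let $\rho_k$ be the distance in the graph with edges $\{x,sx\}$, $s\in S_k$. Choose a clopen partition of $X$ into $d_k+1$ *colours* whose $S_k^{4b_k+2}$-components have bounded size. Call these components *$k$-pieces*. Distinct $k$-pieces of the same colour are at $\rho_k$-distance greater than $4b_k+2$.

Choose a finite symmetric set $1\in T_k\subseteq\Gamma_k$ such that, for every $k$-piece $P$,
$$\rho_k(x,P)\le2b_k+1\ \Longrightarrow\ x\in T_k\cdot\min P.$$
We require $S_{k+1}\supseteq T_kS_kT_k$.

*The maps.* We define maps $\psi_{n,k}$ for $1\le k\le n+1$, by increasing recursion on $n$ and, for fixed $n$, decreasing recursion on $k$. Put $\psi_{n,n+1}=\mathrm{id}$.

Call an index $m\ge k$ *active* at a $k$-piece $P$ if $\psi_{m,k+1}$ is not constant on $S_{k+1}\cdot\min P$. For $n\ge k$, set
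$$a_n(P)=\min\bigl(b_k,\ \#\{m\in[k,n]:m\text{ is active at }P\}\bigr),$$
$$N_n(P)=\{x:\rho_k(x,P)\le2a_n(P)\}.$$
These sets cover $X$, and those of one colour are disjoint. Let $\sigma_{n,k}(x)=\min P$, where $P$ is the $k$-piece of least colour with $x\in N_n(P)$. Define
$$\psi_{n,k}=\psi_{n,k+1}\circ\sigma_{n,k}.$$
We have $\sigma_{n,k}(x)\in T_kx$. All these maps are local: by freeness, each definition involves only finitely many clopen conditions.

**Claim.** *For all $k$ and $x$, there are at most $d_k+1$ indices $n\ge k$ for which $\psi_{n,k}$ is not constant on $S_kx$.*

It suffices to prove the bound for indices $n\le n_0$, where $n_0$ is arbitrary. We use downward induction on $k$. The case $k=n_0+1$ is vacuous.

Assume the bound for $k+1$. Allowing for the index $k$ itself, at most $b_k$ indices in $[k,n_0]$ are active at any given $k$-piece $P$. These indices therefore have distinct values $a_n(P)$.

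Suppose that $\psi_{n,k}$ is not constant on $S_kx$. Then neither is $\sigma_{n,k}$. So for some $k$-piece $P$, the set $S_kx$ meets both $N_n(P)$ and its complement. Hence
$$\rho_k(x,P)\in\{2a_n(P),\ 2a_n(P)+1\}.\tag{2}$$
It follows that
$$\sigma_{n,k}(S_kx)\subseteq T_kS_kT_k\cdot\min P\subseteq S_{k+1}\cdot\min P,$$
so $n$ is active at $P$.

At most one piece of each colour is within distance $2b_k+1$ of $x$. For each such piece, (2) determines $a_n(P)$, and hence determines the active index $n$. This proves the claim.

Finally, put $\phi_n=\psi_{n,1}$. For $n\geq k$ we have $\sigma_{n,k-1}\cdots\sigma_{n,1}(x)\in S_kx$, and so $\phi_n(x)\in\psi_{n,k}(S_kx)$. Let $x$ and $y$ lie in one orbit, and choose $k$ with $y\in S_kx$. By the claim, for all large $n$ the map $\psi_{n,k}$ is constant on both $S_kx$ and $S_ky$. These sets intersect, so $\phi_n(x)=\phi_n(y)$. ∎

**Proof of Theorem A, case 2 and the abelian case.** In case 2, the orbit relation embeds in $E_0$ by Proposition 6.1 and Lemma 3.2. Theorem B gives an orbit equivalence with a ℤ-action. Transporting the generator back to $X$ gives the required homeomorphism.

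A minimal action of an abelian group is free modulo its kernel. Free actions of finitely generated abelian groups have finite dynamic asymptotic dimension [CJMST, Theorem 1.3]. So case 2 applies. ∎

## 7. Non-free actions of polycyclic groups

Let Γ be virtually polycyclic. It is amenable, has countably many subgroups, and satisfies the ascending chain condition on subgroups. In particular,
$$H\subseteq\gamma H\gamma^{-1}\ \Longrightarrow\ H=\gamma H\gamma^{-1}.\tag{3}$$
Subquotients of Γ are virtually polycyclic, so their free actions have finite dynamic asymptotic dimension [CJMST, Theorem 1.3].

**Proposition 7.1.** *The orbit relation of every action of Γ on a space $X$ embeds in $E_0$.*

*Proof.* The *type* of an orbit is the conjugacy class of its stabilizers.

*Step 1: one type at a time.* Fix a conjugacy class $c$ of subgroups. We construct simple reflexive relations $A_n^c$ with the following property: on each orbit of type $c$, they are increasing equivalence relations that eventually relate any two points.

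Choose $H\in c$, and let $N$ be its normalizer. Apply Lemma 5.2 to the action of $W=N/H$ on $Z=\mathrm{Fix}(H)$. By Proposition 6.1, the orbit relation of Ω is an increasing union of closed simple equivalence relations $Q_n$. Put
$$A_n=\{(x,wx):w\in W,\ \text{and }(\omega,w\omega)\in Q_n\text{ for some }\omega\in\tilde Z_x\}.$$
For fixed $n$, only finitely many $w$ occur, each on a compact set of points $x$. So $A_n$ is simple. On each $W$-orbit in $Z_0$, it is a copy of $Q_n$ on the corresponding orbit in Ω.

Let $g_1,g_2,\dots$ be a finite or infinite list of representatives for $\Gamma/N$. Put
$$A_n^c=\Delta\cup\{(g_ix,g_jy):i,j\le n,\ (x,y)\in A_n\}.$$
By (3), an orbit of type $c$ meets $Z$ in a single $W$-orbit, which lies in $Z_0$. Each point of the Γ-orbit is uniquely of the form $g_ix$ with $x$ in this $W$-orbit. This gives the required property.

*Step 2: combining the types.* By the ascending chain condition, the ordinal rank
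$$\mathrm{rk}(H)=\sup\{\mathrm{rk}(H')+1:H'\supsetneq H\}$$
is well defined, and it is invariant under conjugation. Well-order the conjugacy classes by rank, breaking ties by an enumeration. Then $H\subsetneq H'$ implies $[H']<[H]$.

Enumerate the subgroups as $H_1=\{1\},H_2,\dots$, and put
$$\ell_n(x)=\min\{[H_i]:i\le n,\ x\in\mathrm{Fix}(H_i)\}.$$
This function takes finitely many values, each on a constructible set. If the orbit of $x$ has type $c$, then $\ell_n(x)\ge c$ for all $n$, with equality for large $n$.

Starting from $s_0=\mathrm{id}$, define
$$\lambda_n(x)=\min\{\ell_n(y):s_{n-1}(y)=s_{n-1}(x)\},\qquad s_n(x)=\min A_n^{\lambda_n(x)}[s_{n-1}(x)].$$
By induction the maps $s_n$ are simple. Since $s_n(x)$ depends only on $s_{n-1}(x)$, their kernels increase.

Let $x,y$ lie in an orbit of type $c$. We have $c\le\lambda_n\le\ell_n$ on this orbit. So there is $n_0$ with $\lambda_n(x)=\lambda_n(y)=c$ for all $n>n_0$. For these $n$,
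$$s_n(x)=\min A_n^c[s_{n_0}(x)],\qquad s_n(y)=\min A_n^c[s_{n_0}(y)].$$
These two points coincide for large $n$. Hence the orbit relation is $\bigcup_n\ker s_n$, and Lemma 3.2 applies. ∎

**Proof of Theorem A, virtually polycyclic case.** Let $R$ be the orbit relation. Choose $H$ maximal among the subgroups for which $\mathrm{Fix}(H)$ has positive measure for some invariant probability measure. Then
$$Y=\bigcup_{H'\supsetneq H}\mathrm{Fix}(H')$$
is σ-compact and null for every invariant probability measure.

The points with stabilizer exactly $H$ form the set $\mathrm{Fix}(H)\setminus Y$, which has positive measure for some invariant measure. Its translates by distinct cosets of the normalizer $N$ of $H$ are disjoint. Hence $N$ has finite index.

Let $U\subseteq\mathrm{Fix}(H)$ be a minimal nonempty closed $N$-invariant set. Its finitely many Γ-translates cover $X$, so $U$ has nonempty interior. The interior is $N$-invariant, so by minimality $U$ is clopen.

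Averaging over $\Gamma/N$ shows that $Y$ is null for every $N$-invariant probability measure on $U$. Thus $W=N/H$ acts minimally and essentially freely on the Cantor space $U$. If $x\in U\setminus Y$ and $\gamma x\in U$, then $H\subseteq\gamma H\gamma^{-1}$, so $\gamma\in N$ by (3). Hence the $R|U$-class of every $x\in U\setminus Y$ is its $W$-orbit.

Apply Lemma 5.3 and Proposition 5.1 to the action of $W$ on $U$. We obtain a minimal AF relation $F\subseteq R|U$ whose invariant measures are $W$-invariant, so that $Y\cap U$ is $F$-thin. The relations $F$ and $R|U$ therefore have the same classes outside a σ-compact $F$-thin set. By Proposition 7.1 and Corollary 4.4, $R|U$ is AF.

By minimality and compactness, there is a local map $r:X\to U$. Preimages of elementary relations under $r\times r$ are elementary, and $R=(r\times r)^{-1}(R|U)$. So $R$ is AF, and (F1) completes the proof. ∎

## 8. Proofs of the corollaries

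**Proof of Corollary D.** The invariant measures and the full group depend only on the orbit relation. By Theorem A, we may therefore replace both actions by minimal homeomorphisms. For these, (1)⇔(2) is (F1), and (1)⇔(3) is proved in [IM, §5]. ∎

For the same reason, the theorems of [IM] on full groups of minimal homeomorphisms hold for all actions in Theorem A. In particular, their full groups are coanalytic non-Borel and topologically simple.

**Proof of Corollary E.** The implication (2)⇒(1) follows from Theorem B.

Assume (1), and let Γ be a countable amenable group. Every Cantor action of Γ embeds equivariantly in the shift on $X=2^{\mathbb N\times\Gamma}$, so it suffices to treat this shift.

The amenable group $\bigl(\bigoplus_{\mathbb N\times\Gamma}\mathbb Z_2\bigr)\rtimes\Gamma$ acts minimally on $X$ by translations and shifts. Its only invariant probability measure is Haar measure, for which the action is essentially free. By (1) and (F1), its orbit relation is an increasing union of elementary relations $F_n$.

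Exhaust Γ by increasing finite symmetric sets $S_n\ni1$. Let $D_n$ be the equivalence relation generated by
$$F_n\cap\{(x,sx):x\in X,\ s\in S_n\}.$$
Its classes have bounded size, so $D_n$ is simple for the action of Γ. The $D_n$ increase to the orbit relation of Γ, and Lemma 3.2 gives (2). ∎
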